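\documentclass[reqno,11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pt}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bP}{\mathbf P}
\newcommand{\Pg}{P_\gamma}

\begin{document}
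\title{Prandtl's boundary layer from the Boltzmann theory without analyticity: steady flows at every subsonic Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the nonlinear Prandtl equations from the stationary hard-sphere Boltzmann equation in a half-space with diffuse reflection. The wall slides at any subsonic speed, and its velocity and temperature vary periodically along it. The relative variation must lie below a fixed constant in the Wiener algebra; it need not be analytic, or even differentiable. We construct solutions that obey a single bound for all Reynolds numbers. As the Reynolds number tends to infinity, they converge uniformly to the local Maxwellian of a non-shear compressible Prandtl layer. The Mach number may stay fixed or tend to zero at any rate. The layer selects the state of the gas at infinity, and at low Mach number we obtain the Batchelor--Wood formula. The main tool is a scale-invariant algebra built on the parity of the distribution function in the normal velocity.
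\end{abstract}

\tableofcontents

\section{Introduction}
We study the stationary Boltzmann equation
\begin{equation}\label{BE}
\xi\cdot\nabla_xF=\frac1{\e\kappa}Q(F,F),\qquad x\in\T^2\times\R_+,\quad\xi\in\R^3,
\end{equation}
where $\T=\R/2\pi\mathbb Z$, together with the diffuse reflection law
\begin{equation}\label{BC}
F(x,\xi)=\frac{1}{2\pi T_w^2}\,e^{-\frac{|\xi-u_w|^2}{2T_w}}\int_{\tilde\xi_3<0}F(x,\tilde\xi)|\tilde\xi_3|\,d\tilde\xi,\qquad x_3=0,\quad\xi_3>0 .
\end{equation}
The collision operator is that of hard spheres,
\[
Q(F,G)=\frac12\int_{\R^3\times\mathbb S^2}|(\xi-\xi_*)\cdot\mathbf n|\,\big(F'G'_*+G'F'_*-FG_*-GF_*\big)\,d\mathbf n\,d\xi_* ,
\]
with the usual notation for the values before and after a collision. The wall velocity and temperature are
\[
u_w=\e\,(1+g_1(x_1),\,g_2(x_1),\,0),\qquad T_w=1+\e g_0(x_1),
\]
and we look for solutions independent of $x_2$. Thus $\e\sqrt{3/5}$ is the Mach number, $1/\kappa$ is the Reynolds number and $\ell=\e\kappa$ is the Knudsen number.

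Passing from kinetic theory to fluid equations is part of Hilbert's sixth problem. At large Reynolds number the difficulty is at the wall. If reflection is specular or almost specular, the viscous layer is weak and linear \cite{GHW,JLT}. Under \eqref{BC} it is as strong as the flow itself, and should obey Prandtl's nonlinear equations. Jang and Kim \cite{JK} proved the incompressible Euler limit for analytic data by following an exact Navier--Stokes solution, with a Mach number exponentially small in terms of $\kappa$. Kim and Nguyen \cite{KN} reached algebraic relations between $\e$ and $\kappa$ and derived a Prandtl expansion directly. Jiang, Wang, Wu and Zhang \cite{JWWZ} included Knudsen layers and Maxwell reflection. These theorems require analyticity, a finite time interval and a vanishing Mach number. In \cite{KN,JWWZ} the leading layer is also a shear flow, on which the convective terms of Prandtl's equations vanish. For the initial value problem, analyticity is a natural hypothesis \cite{SC}, because of the instabilities found in \cite{Gre,GVD}.

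In fluid mechanics, the steady problem is where Prandtl's theory has been justified in finite regularity. We refer to \cite{GN} for a moving plate, to \cite{GI} for a plate at rest and to \cite{GW} for compressible fluids. When the streamlines are closed or periodic, the layer also determines the outer flow, as predicted by Batchelor \cite{Bat} and Wood \cite{Wood}. Fei, Gao, Lin and Tao \cite{FGLT} proved this for the incompressible Navier--Stokes equations in a disk whose wall speed is smooth and close to a constant. See \cite{FPZ,JT} for periodic channels.

The corresponding kinetic theory has been formal \cite{SBGS}. Rigorous steady limits in more than one space dimension concern bounded Reynolds numbers. In \cite{EGKM2} the wall data vary by an amount comparable to the Knudsen number. In the ghost effect regime \cite{EGMW} the temperature variation is finite, but the velocity is comparable to the Knudsen number. At finite Mach number there are results in a slab \cite{ELM}, and results at fixed Knudsen number \cite{EGKM1,DLY,CZ}.

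The goal of this paper is to derive a nonlinear Prandtl layer from \eqref{BE}--\eqref{BC} with no analyticity, no shear structure and no relation between $\e$ and $\kappa$. Let $z=x_3/\sqrt\kappa$. The unknowns in the layer are $w=(w_0,w_1,w_2)(x_1,z)$ and the normal mass flux $\mm(x_1,z)$. Put
\[
T=1+\e w_0,\qquad\rho=1/T,\qquad U=1+w_1,
\]
and, for $j=1,2$,
\begin{align*}
\Phi_j&=w_j,&D_j&=\lambda_j\sqrt T\,\pt_zw_j,\\
\Phi_0&=\tfrac52w_0+\tfrac\e2(w_1^2+w_2^2),&D_0&=\lambda_0\sqrt T\,\pt_zw_0+\e(w_1D_1+w_2D_2).
\end{align*}
Here $\lambda_1=\lambda_2$ and $\lambda_0$ are the viscosity and heat conductivity coefficients \eqref{lambda}. The compressible Prandtl system at constant pressure is
\begin{equation}\label{Pr}
\begin{cases}
\pt_1(\rho U)+\pt_z\mm=0,\\
\pt_1(\rho U\Phi_j)+\pt_z(\mm\Phi_j)=\pt_zD_j,\qquad j=0,1,2,\\
w|_{z=0}=g,\qquad\mm|_{z=0}=0.
\end{cases}
\end{equation}
No value is prescribed at $z=\infty$. For $\e=0$ the system contains the classical equations $U\pt_1U+\mm\pt_zU=\lambda_1\pt_z^2U$ and $\pt_1U+\pt_z\mm=0$.

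Let $M[\rho,u,T]=\rho(2\pi T)^{-3/2}e^{-|\xi-u|^2/2T}$, and set
\[
v=\xi-\e e_1,\qquad\mu=M[1,\e e_1,1]=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad\|g\|_A=\sum_{k\in\mathbb Z}|\hat g_k| .
\]
The quantity below does not depend on $x_3$, and we fix the amount of gas by requiring
\begin{equation}\label{norm}
\frac1{2\pi}\int_\T\int_{\R^3}\xi_3^2F\,d\xi\,dx_1=1 .
\end{equation}
Equation \eqref{BE} is understood along every straight line with $\xi_3\ne0$.

\begin{theorem}\label{T1}
Fix $\e_*<\sqrt{5/3}$. There are $\eta,C>0$ such that the following holds for all $0<\e\le\e_*$, all $\kappa>0$ and all $g$ with $\|g\|_A\le\eta$. Problem \eqref{BE}, \eqref{BC}, \eqref{norm} has a solution $F\ge0$ with
\[
|F-\mu|\le C\e\|g\|_A\,(1+|v|)^{-4}\sqrt\mu .
\]
It is the only solution with $\|F/\mu-1\|_{\cX}\le C\e\eta$, for the norm defined in \eqref{X}. As $x_3\to\infty$, it converges uniformly to a constant Maxwellian $M[1/T_F,u_F,T_F]$ with $u_{F,3}=0$.
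\end{theorem}

\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1}, let $w$ be the solution of \eqref{Pr} given by Proposition \ref{P-Pr}, and let $M^P=M[\rho,\e(U,w_2,0),T]$, evaluated at $z=x_3/\sqrt\kappa$. Then
\[
\mathcal E(\kappa):=\sup_{0<\e\le\e_*}\ \sup_{x,\xi}\ (1+|v|)^4\,\frac{|F-M^P|}{\e\sqrt\mu}\longrightarrow0\qquad\text{as }\kappa\to0 .
\]
If $g$ is smooth, then $\mathcal E(\kappa)\le C_g\sqrt\kappa$.
\end{theorem}

\begin{corollary}\label{C3}
If $\e\to0$ and $\kappa\to0$ in any manner, then
\[
\frac{u_{F,1}}\e\longrightarrow\Big(\frac1{2\pi}\int_\T(1+g_1)^2\,dx_1\Big)^{1/2},
\]
which is the Batchelor--Wood formula. If $g_1=g_2=0$, $\e$ is fixed and $\kappa\to0$, then
\[
T_F\longrightarrow\Big(\frac1{2\pi}\int_\T\sqrt{T_w}\,dx_1\Big)^2 .
\]
\end{corollary}

Since $\eta$ does not depend on $\e$ or $\kappa$, the tangential variation and the convective terms are present at leading order. To our knowledge, this is the first derivation of a nonlinear Prandtl layer from the Boltzmann equation without analyticity, and the first for a stationary flow. The data may be nowhere differentiable, whereas the Navier--Stokes result of \cite{FGLT} is proved for smooth data. The function $F(x_1+t,x_3,\xi+\e e_1)$ solves the evolution equation
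\[
\pt_tF+\e^{-1}\xi\cdot\nabla_xF=(\kappa\e^2)^{-1}Q(F,F)
\]
of \cite{KN} for all $t\in\R$. Hence the theorems also provide unsteady layers that are valid for all time. When $g_1=g_2=0$, the wall is at rest in this frame and carries a travelling temperature wave.

The hypotheses are of a different kind from those of \cite{JK,KN,JWWZ}. We use that $g$ is small and that the wall speed does not vanish. We do not treat the Blasius flow or the general initial value problem, and we make no claim about dynamical stability.

\subsection*{Ideas of the proof}
We linearize at the global Maxwellian $\mu$ and measure distance in mean free paths. A tangential frequency $k$ then becomes $\delta=\ell k$. Because the wall slides, this mode has a viscous layer of thickness $1/\sigma$, where $\sigma=\sqrt{\e|\delta|}$. As in \cite{GN,FGLT}, the sliding is the source of coercivity. A source that is even in $v_3$ is amplified by $1/\e$, which is the natural size. An odd source, such as a shear stress, can be amplified by $1/\sigma$. In fluid terms, the dangerous term is $\pt_3(u_1u_3)$.

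Kim and Nguyen \cite{KN} control the normal velocity through conservation of mass, at the price of a tangential derivative. In our setting the sliding wall returns exactly what is lost, provided that one normal derivative may fall on the solution. Boltzmann solutions do not have such a derivative at the wall. We therefore make two substitutions. The normal velocity is replaced by the whole odd part of $F$. The normal derivative is replaced by the sum of the oscillations over intervals of one mean free path.

The resulting norm has two properties: the collision operator is bounded in it (Lemma \ref{L-alg}), and so is the linearized solution operator, uniformly in $\delta\in\R$ (Proposition \ref{P-lin}). Theorem \ref{T1} then follows from the contraction principle. Since nothing is lost, Theorem \ref{T2} needs only a first-order approximate solution. No Knudsen layer is constructed.

For the linear estimate we separate eight moments from the rest of the solution, as in the theory of the Milne problem \cite{BCN,CGS}. The moments solve three heat equations and one acoustic system, which has no oscillating solutions precisely when the wall is subsonic. We also use the $L^2$--$L^\infty$ method and test function arguments of \cite{Guo,EGKM1}. Wiener norms were used for the Boltzmann equation in \cite{DLSS}, and recently in the half-space in \cite{CCD}.

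We assume $\e_*\ge1$, with no loss of generality. Unless stated otherwise, the constants in $\lesssim$ depend only on $\e_*$. We use the convention $0\cdot\infty=0$.

\section{Analysis of the Euler and Prandtl equations}
\subsection{Wiener norms for the Prandtl equations}
Let $\alpha\ge0$, and let $\omega_k\ge1$ satisfy $\omega_{k+l}\le\omega_k\omega_l$. With $\|\cdot\|_{1,\alpha}=\|e^{\alpha z}\cdot\|_{L^1(\R_+)}$, define
\[
\|w\|_{\cY}=\sum_k\omega_k\Big(|\hat w_k(0)|+\|\hat w_k'\|_{1,\alpha}+|k|^{1/2}\|\hat w_k\|_{1,\alpha}\Big).
\]
This norm controls $\sum_k\omega_k\|\hat w_k\|_\infty$. Since $|k+l|^{1/2}\le|k|^{1/2}+|l|^{1/2}$, the space $\cY$ is an algebra, with a constant independent of $\alpha$ and $\omega$. The default choice is $\alpha=0$, $\omega=1$. For rough data, \eqref{Pr} is understood mode by mode. The proof below shows that the series defining $\mm\Phi_j$ converge.

\begin{proposition}\label{P-Pr}
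There are $\eta,C>0$ such that, for $0\le\e\le\e_*$ and $\|g\|_A\le\eta$, system \eqref{Pr} has a unique solution with $\|w\|_\cY\le C\eta$. It depends on $(g,\e)$ in a Lipschitz manner, and it tends to a constant $w_\infty$ as $z\to\infty$.

If $g$ is smooth, then $\mm$ tends to a smooth function $\mm_\infty(x_1)$ of mean zero. All derivatives of $w-w_\infty$ and $\mm-\mm_\infty$ are then $O(e^{-cz})$, uniformly in $\e$. For the data $tg$, $0\le t\le1$, these bounds are uniform, and the solution is continuous in $t$ in the corresponding norms.
\end{proposition}
\begin{proof}
Let $c_0=5/2$, $c_1=c_2=1$ and $q_j=\mm\Phi_j-D_j$. The system reads
\begin{equation}\label{Pr2}
\lambda_j\pt_zw_j+q_j=H_j,\qquad\pt_zq_j=-c_j\pt_1(w_j+R_j),
\end{equation}
where
\[
H_j=\mm\Phi_j-(D_j-\lambda_j\pt_zw_j),\qquad c_jR_j=\rho U\Phi_j-c_jw_j,\qquad\mm=-\int_0^z\pt_1(\rho U)\,dz' .
\]
For small $w$ we have $\|R_j\|_\cY\lesssim\|w\|_\cY^2$. The term $D_j-\lambda_j\pt_zw_j$ is quadratic as well, in the norm $\sum_k\omega_k\|\cdot\|_{1,\alpha}$.

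Next, $\hat\mm_0=0$, $\hat\mm_l(0)=0$ and $\|\hat\mm_l'\|_{1,\alpha}=|l|\,\|\widehat{(\rho U)}_l\|_{1,\alpha}$. Consider a product $\hat\mm_l\hat\Phi_{k-l}$ with $l\neq0$. If $|l|\le2|k|$, we estimate its derivative:
\[
|k|^{-1/2}\|(\hat\mm_l\hat\Phi_{k-l})'\|_{1,\alpha}\lesssim|l|^{-1/2}\|\hat\mm_l'\|_{1,\alpha}\big(|\hat\Phi_{k-l}(0)|+\|\hat\Phi_{k-l}'\|_{1,\alpha}\big).
\]
Otherwise $|l|\le2|k-l|$, and we estimate the product itself:
\[
\|\hat\mm_l\hat\Phi_{k-l}\|_{1,\alpha}\lesssim|l|^{-1/2}\|\hat\mm_l'\|_{1,\alpha}\;|k-l|^{1/2}\|\hat\Phi_{k-l}\|_{1,\alpha}.
\]
Hence $\hat H_k=H_k^1+H_k^2$, with $H_0^2=0$, $H^2_k(0)=0$ and
\[
\sum_k\omega_k\|H^1_k\|_{1,\alpha}+\sum_{k\ne0}\omega_k|k|^{-1/2}\|(H_k^2)'\|_{1,\alpha}\lesssim\|w\|_\cY^2 .
\]
The same estimates apply to differences.

Given $H$ and $R$, we solve \eqref{Pr2} mode by mode. For $k\ne0$ we use Lemma \ref{L-heat} with $\sigma=|k|^{1/2}$. For $k=0$, the function $\hat q_0$ is constant and integrable, so it vanishes, and the first equation determines the mean of $w$. For $\alpha$ below a fixed constant, this defines a contraction on a small ball of $\cY$ whenever $\sum_k\omega_k|\hat g_k|\le2\eta$. The first part of the proposition follows.

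Let $g$ be smooth and $n\in\mathbb N$. Take $\alpha>0$ and $\omega_k=(1+\theta|k|)^n$, with $\theta>0$ so small that $\sum_k\omega_k|\hat g_k|\le2\eta$. The same contraction shows that all $x_1$-derivatives of $w$, $\mm$ and $q$ are bounded, and that $w-w_\infty$ and $\mm-\mm_\infty$ are $O(e^{-\alpha z})$. The system expresses $\pt_z(w,\mm,q)$ as a smooth function of $(w,\mm,q,\pt_1w)$. By induction all derivatives are bounded. Interpolation gives their exponential decay and the continuity in $t$.
\end{proof}

\begin{lemma}\label{L-BW}
If $\e=0$, then $U_\infty^2=\frac1{2\pi}\int_\T(1+g_1)^2$. If $\e>0$ and $g_1=g_2=0$, then $\sqrt{T_\infty}=\frac1{2\pi}\int_\T\sqrt{T_w}$.
\end{lemma}
\begin{proof}
This is the classical argument of \cite{Bat,Wood}. By Lipschitz dependence we may take $g$ smooth. In the von Mises variables $(x_1,\Psi)$, with $\Psi=\int_0^z\rho U\,dz'$, we have $\pt_z=\rho U\pt_\Psi$ and $\pt_1\Phi_j=\pt_\Psi D_j$. The average of $D_j$ at fixed $\Psi$ is therefore constant, and it vanishes at infinity. If $\e=0$, then $D_1=\frac12\lambda_1\pt_\Psi(U^2)$. If $g_1=g_2=0$, the iteration above preserves $w_1=w_2=0$, and $D_0=2\e^{-1}\lambda_0\pt_\Psi\sqrt T$. Integrating in $\Psi$ gives both formulas.
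\end{proof}

\subsection{The outer flow and the fluid error}\label{S-outer}
In this subsection $g$ is smooth, $h=\sqrt\kappa$ is small, and constants may depend on $g$. For a function of $(x_1,x_3)$ we write $R=O_b(A)$ or $R=O_e(A)$ if, respectively,
\[
|\pt_1^i(h\pt_3)^nR|\le C_{i,n}Ae^{-cx_3/h}\qquad\text{or}\qquad|\pt_1^i\pt_3^nR|\le C_{i,n}Ae^{-cx_3}
\]
for all $i,n$, with $c>0$ and $C_{i,n}$ independent of $\e$ and $h$. Note that $O_b(A)\,O_e(A')=O_b(AA')$.

The layer displaces the outer flow. For small $\eta$, the number $\beta^2=1-\frac35\e^2\rho_\infty U_\infty^2$ is bounded below. Define
\[
\chi=-\sum_{k\ne0}\frac{\hat\mm_{\infty,k}}{\rho_\infty\beta|k|}\,e^{ikx_1-\beta|k|x_3},\qquad p^e=-\rho_\infty U_\infty\pt_1\chi .
\]
Then $\beta^2\pt_1^2\chi+\pt_3^2\chi=0$, and $\rho_\infty\pt_3\chi=\mm_\infty$ at $x_3=0$. The mass flux
\[
\bJ=(\bJ_1,\bJ_3)=\big(\rho U+h\rho_\infty\beta^2\pt_1\chi,\ \ h(\mm-\mm_\infty+\rho_\infty\pt_3\chi)\big)
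\]
is exactly divergence free in $(x_1,x_3)$, and $\bJ_3=0$ at the wall. Set
\[
T^a=T\big(1+\tfrac25\e^2hp^e\big),\qquad\rho^a=\frac{1+\e^2hp^e}{T^a},\qquad u^a=\Big(\frac{\bJ_1}{\rho^a},\,w_2,\,\frac{\bJ_3}{\rho^a}\Big),
\]
\[
\Phi^a_0=\frac5{2\e}(T^a-1)+\frac\e2|u^a-e_1|^2,\qquad(\Phi_1^a,\Phi_2^a,\Phi_3^a)=u^a-e_1 .
\]
The errors in the balance of energy and momentum are
\begin{equation}\label{Delta}
\begin{aligned}
\Delta_0&=\bJ\cdot\nabla\Phi_0^a-\e h\pt_1p^e-\pt_zD_0,&\Delta_1&=\bJ\cdot\nabla\Phi_1^a+h\pt_1p^e-\pt_zD_1,\\
\Delta_2&=\bJ\cdot\nabla\Phi_2^a-\pt_zD_2,&\Delta_3&=\bJ\cdot\nabla\Phi_3^a+h\pt_3p^e-h\pt_1D_1 .
\end{aligned}
\end{equation}
The \emph{outer part} of such an expression is obtained by replacing $(w,\mm)$ with $(w_\infty,\mm_\infty)$.

\begin{lemma}\label{L-Delta}
We have $\Delta_j=O_b(h)+O_e(h^2)$, the second term being the outer part. For $j=0,1,2$, the average in $x_1$ of the outer part is $O_e(h^3)$.
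\end{lemma}
\begin{proof}
Set $\Phi_3=0$. Expanding in $h$ and using $\rho_\infty T_\infty=1$ gives
\[
\Phi^a=\Phi+h\Phi^e+O_b(h)+O_e(h^2),\qquad\Phi^e=(-\e\pt_1\chi,\ \pt_1\chi,\ 0,\ \pt_3\chi).
\]
Since $\rho_\infty\pt_3\chi-\mm_\infty$ vanishes at the wall, its product with $\pt_z\Phi_j$ is $O_b(h)$. Therefore
\[
\bJ\cdot\nabla\Phi_j^a=\rho U\pt_1\Phi_j+\mm\pt_z\Phi_j+h\rho_\infty U_\infty\pt_1\Phi_j^e+O_b(h)+O_e(h^2).
\]
For $j\le2$, the first two terms equal $\pt_zD_j$ by \eqref{Pr}. For every $j$, the third term cancels the pressure term in \eqref{Delta}. This proves the first claim.

Let a bar denote the average in $x_1$. For $j\le2$, the average of the outer part of $\Delta_j$ is $\pt_3\overline{\bJ_3\Phi^a_j}$, computed with the outer parts of both factors. The formula for $\chi$ gives $\overline{\pt_3\chi}=0$ and $\overline{\pt_3\chi\,\pt_1\chi}=0$. So the terms of order $h$ and $h^2$ vanish.
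\end{proof}

\section{Analysis of the Boltzmann equation}
\subsection{Preliminaries}
We write $F=\mu(1+f)$ and $\la f\ra=\int f\mu\,dv$, and set
\[
\Gamma(f,f')=\mu^{-1}Q(\mu f,\mu f'),\qquad Lf=-2\Gamma(1,f)=\nu f-Kf,\qquad B=\nu^{-1}\Gamma .
\]
Let $E$ be the space of Borel functions on $\{v_3\ne0\}$ with finite norm
\[
\|f\|_E=\sup_v\,(1+|v|)^4\sqrt\mu\,|f| .
\]
The map $(\rho,u,T)\mapsto M[\rho,u,T]/\mu\in E$ is holomorphic in a fixed neighbourhood of $(1,\e e_1,1)$. We use the following classical facts on hard spheres; see \cite[Chapter 3]{Gla} and \cite{Guo}.
\begin{itemize}
\item[(a)] The collision frequency satisfies $\nu\sim1+|v|$. The operator $L$ is self-adjoint in $L^2(\mu\,dv)$ and has kernel spanned by $1,v,|v|^2$. If $\bP$ is the orthogonal projection on this kernel and $f^\perp=f-\bP f$, then $\la\bar fLf\ra\gtrsim\la\nu|f^\perp|^2\ra$. Also $\bP\Gamma=0$, and $\Gamma$ commutes with orthogonal transformations of $v$.
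\item[(b)] The operator $\sqrt\mu K\mu^{-1/2}$ and its gain part have kernels bounded by a function $\mathsf k(v,v')\lesssim|v-v'|^{-1}e^{-|v-v'|^2/10}$, and
\[
\int\mathsf k(v,v')(1+|v'|)^{-n}dv'\le C_n(1+|v|)^{-n-1},\qquad n\ge0 .
\]
\item[(c)] The bilinear map $B$, its gain part and its loss part are bounded on $E$.
\end{itemize}
The operator $\cI S=L^{-1}\big((\nu S)^\perp\big)$ is bounded on $E$. Indeed, (a) bounds $f=\cI S$ in $L^2(\mu\,dv)$, and one then iterates $f=\nu^{-1}(Kf+(\nu S)^\perp)$ using (b).

Let $\psi_0=(|v|^2-5)/2$, $\psi_1=v_1$ and $\psi_2=v_2$, so that $\la\psi_j^2\ra=c_j$. The functions $v_3\psi_j$ are orthogonal to $\ker L$. We put
\begin{equation}\label{lambda}
A_j=L^{-1}(v_3\psi_j)\in E,\qquad\lambda_j=\la v_3\psi_jA_j\ra>0 .
\end{equation}
Each $A_j$ has the same parities as $v_3\psi_j$.

At the wall, let
\[
\Pg f=\sqrt{2\pi}\int_{v_3<0}f|v_3|\mu\,dv,\qquad|f|_\gamma^2=\la|v_3|\,|f|^2\ra .
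\]
We call $b\in E$ \emph{admissible} if it vanishes for $v_3<0$ and $\la v_3b\ra=0$. If $f=\Pg f+b$ on $\{v_3>0\}$ with $b$ admissible, then
\begin{equation}\label{bdry}
\la v_3f\ra=0,\qquad\la v_3|f|^2\ra=2|b|_\gamma^2-|f-\Pg f|^2_\gamma .
\end{equation}

\subsection{Function spaces}
Let $y=x_3/\ell$ and $I_n=[n,n+1]$. For a Borel function $f(y,v)$, define
\[
\|f\|_W=\sum_{n\ge0}\sup_{y\in I_n}\|f(y)\|_E,\qquad\|f\|_V=\|f(0)\|_E+\sum_{n\ge0}\sup_{y,y'\in I_n}\|f(y)-f(y')\|_E .
\]
We use the same norms for scalar functions. Clearly $\sup_y\|f\|_E\le\|f\|_V\le3\|f\|_W$. If $\tilde f$ is the piecewise linear interpolant of $f$ at the integers, then
\begin{equation}\label{interp}
\|\tilde f'\|_W+\|f-\tilde f\|_W\lesssim\|f\|_V .
\end{equation}
For $0<\sigma\le1$, let
\[
\|f\|_{[\sigma]}=\inf\big\{\|f^1\|_W+\sigma^{-1}\|f^2\|_V:\ f=f^1+f^2\big\},
\]
and let $\|f\|_{[0]}=\|f\|_W$. Denote by $f^{\rm e}$ and $f^{\rm o}$ the even and odd parts of $f$ in $v_3$. For $\delta\in\R$ we set $\sigma=\min\{1,\sqrt{\e|\delta|}\}$ and
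\begin{equation}\label{X}
\cN_\delta(f)=\|f\|_V+\sigma\|f\|_W+\e\|f^{\rm o}\|_{[\sigma]},\qquad\|f\|_\cX=\sum_{k\in\mathbb Z}\cN_{\ell k}(\hat f_k).
\end{equation}
The second norm applies to functions $f=\sum_k\hat f_k(y,v)e^{ikx_1}$, and defines a Banach space $\cX$. Lemma \ref{L-alg} gives
\begin{equation}\label{alg}
\|B(f,f')\|_\cX\lesssim\|f\|_\cX\|f'\|_\cX .
\end{equation}

With $\delta=\ell k$, each Fourier mode of the linearized problem solves
\begin{equation}\label{mode}
v_3f'+i\delta(v_1+\e)f+Lf=G,\qquad f(0)=\Pg f(0)+b\quad\text{on }\{v_3>0\}.
\end{equation}
The main estimate of the paper is the following.

\begin{proposition}\label{P-lin}
Let $0<\e\le\e_*$ and $\delta\in\R$. Let $b$ be admissible, and let $G=\nu S$ with $\bP G=0$ and $\cN_\delta(S)<\infty$. Then \eqref{mode} has a unique solution with $\cN_\delta(f)<\infty$, where for $\delta=0$ we also require $\la v_3^2f\ra=0$. It satisfies
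\[
\cN_\delta(f)\lesssim\e^{-1}\cN_\delta(S)+\|b\|_E .
\]
\end{proposition}

\subsection{Conservation laws}
We use the eight moments
\[
p=\la v_3^2f\ra,\qquad m=\la v_3f\ra,\qquad a_j=\lambda_j^{-1}\la v_3A_jf\ra,\qquad q_j=\la v_3\psi_jf\ra,\qquad j=0,1,2 .
\]
By parity and \eqref{lambda}, they are dual to the functions $1$, $v_3$, $\psi_j$, $A_j/\lambda_j$. Hence
\begin{equation}\label{split}
f=p+mv_3+\sum_ja_j\psi_j+\sum_jq_j\frac{A_j}{\lambda_j}+\cR f ,
\end{equation}
where the eight moments of $\cR f$ vanish, and
\begin{equation}\label{flux}
\la v_3|f|^2\ra=2\,{\rm Re}(p\bar m+a\cdot\bar q)+\la v_3|\cR f|^2\ra .
\end{equation}
The projection $\cR$ is bounded on $E$ and on $L^2(\nu\mu\,dv)$, and it preserves parity. It vanishes on $\ker L$, so $\cR f=\cR f^\perp$. In particular $L$ is coercive on the range of $\cR$. The moments $m,a,q$ vanish on constants, so at the wall they are bounded by $C|f-\Pg f|_\gamma$.

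For a solution of \eqref{mode}, put $G_\delta=G-i\delta(v_1+\e)f$. Testing with $1$, $v_3$, $\psi_j$ and $A_j$ gives
\begin{equation}\label{laws}
m'=\la G_\delta\ra,\qquad p'=\la v_3G_\delta\ra,\qquad q_j'=\la\psi_jG_\delta\ra,\qquad\lambda_ja_j'+q_j=\la A_jG_\delta\ra .
\end{equation}
Inserting \eqref{split} into the equation and using \eqref{laws}, we find
\begin{equation}\label{Req}
v_3(\cR f)'+L\cR f=\Pi G_\delta,
\end{equation}
where
\[
\Pi G=G-v_3\Big(\la v_3G\ra+\la G\ra v_3+\sum_j\lambda_j^{-1}\big(\la A_jG\ra\psi_j+\la\psi_jG\ra A_j\big)\Big).
\]
Note that $\|\nu^{-1}\Pi G\|_E\lesssim\|\nu^{-1}G\|_E$.

\subsection{The $L^2$ estimate}
We write $\|\cdot\|$ for the norm of $L^2(\R_+)$ or of $L^2(dy\,\mu\,dv)$, and $\|\cdot\|_1$ for that of $L^1(\R_+)$.

\begin{lemma}\label{L-L2}
Let $c>0$, $|\delta|\ge c\e$ and $d=\min\{1,|\delta|\}$. There are $\alpha_0,C>0$, depending only on $c$ and $\e_*$, with the following property. Let $f$ solve \eqref{mode}, with $b$ admissible and $\nu^{1/2}f,\ \nu^{-1/2}G\in L^2$. If $\phi=e^{-\alpha d|y-y_0|}$ with $0\le\alpha\le\alpha_0$ and $y_0\ge0$, then
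\[
\|\phi\nu^{1/2}f^\perp\|+d\|\phi\nu^{1/2}f\|\le C\big(d^{-1}\|\phi\nu^{-1/2}G\|+\phi(0)\|b\|_E\big).
\]
\end{lemma}
\begin{proof}
Let $\cD=\|\nu^{1/2}f^\perp\|+|f(0)-\Pg f(0)|_\gamma$. We first prove
\begin{align}
d\|(a,m)\|&\lesssim\cD+\|\nu^{-1/2}G\|,\label{am}\\
\|p\|&\lesssim\e\|(a,m)\|+\cD+|\delta|^{-1}\big(\|\la v_1G\ra\|+\|\la v_3G\ra\|\big).\label{pp}
\end{align}

\emph{Bounding $a$ and $m$.} Put $\Lambda=(1+|\delta|)\cD+\|\nu^{-1/2}G\|$, and write $X\approx0$ if $\|X\|\lesssim\Lambda$. The last equation in \eqref{laws} gives $a_0'\approx0$, $a_2'\approx0$ and $a_1'+i\delta m\approx0$.

Now test \eqref{mode} with $\varphi_0=v_1\psi_0$, $\varphi_1=(v_1^2-v_2^2)/2$ and $\varphi_2=v_1v_2$. Both $\varphi_j$ and $v_3\varphi_j$ are orthogonal to $\ker L$. So $s_j=\la v_3\varphi_jf\ra$ satisfies
\[
i\delta c_ja_j+s_j'\approx0,\qquad\|s_j\|+|s_j(0)|\lesssim\cD .
\]
Testing with $\varphi=(v_3^2-v_2^2)/2$ shows that $\tilde m=\la v_3\varphi f\ra$ satisfies $\tilde m'\approx0$ and $\|\tilde m-m\|+|\tilde m(0)|\lesssim\cD$.

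Multiply the relation for $s_j$ by $\overline{i\delta a_j}$, multiply $a_1'+i\delta\tilde m\approx0$ by $\overline{i\delta\tilde m}$, and integrate by parts. The boundary terms are $O(|\delta|\cD^2)$. For $X=|\delta|\,\|(a,\tilde m)\|$ we obtain $X^2\lesssim X\Lambda+\Lambda^2$, which gives \eqref{am}.

\emph{Bounding $p$.} Let $\Lambda_1$ be $|\delta|$ times the right side of \eqref{pp}. By \eqref{laws},
\[
\|q_1'+i\delta p\|+\|p'\|+|\delta|\|q_1\|\lesssim\Lambda_1 .
\]
Multiply $q_1'+i\delta p$ by $\overline{i\delta p}$ and integrate by parts. The boundary term satisfies
\[
|\delta|\,|q_1(0)p(0)|\le2\big(|\delta|\|q_1\|\cdot\|q_1'\|\cdot|\delta|\|p\|\cdot\|p'\|\big)^{1/2}\lesssim\Lambda_1\big(|\delta|\|p\|+\Lambda_1\big).
\]
Hence $\delta^2\|p\|^2\lesssim\Lambda_1|\delta|\|p\|+\Lambda_1^2$, which gives \eqref{pp}.

\emph{The weight.} The function $\phi f$ solves \eqref{mode} with source $\phi G+\phi'v_3f$ and boundary datum $\phi(0)b$. From now on $\cD$ refers to $\phi f$. Put
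\[
Z=\cD+d\|\phi(a,m)\|+\|\phi p\|,\qquad\mathcal G=d^{-1}\|\phi\nu^{-1/2}G\| .
\]
Then $d\|\phi\nu^{1/2}f\|\lesssim Z$. In \eqref{pp}, the new source enters only through $\phi'q_1$ and $\phi'p$. Since $\e\lesssim d$, estimates \eqref{am} and \eqref{pp} give $Z\lesssim\cD+\mathcal G+\alpha Z$. The energy identity, together with \eqref{bdry} and \eqref{flux}, gives
\[
\cD^2\lesssim\phi(0)^2\|b\|_E^2+\mathcal GZ+\alpha d\int\phi^2\big|\la v_3|f|^2\ra\big|\,dy\lesssim\phi(0)^2\|b\|_E^2+\mathcal GZ+\alpha Z^2 .
\]
We conclude by taking $\alpha_0$ small.
\end{proof}

\subsection{$L^\infty$ estimates}
\begin{lemma}\label{L-Linf}
Let $f$ solve the equation in \eqref{mode}. Suppose that $f(0)=\iota\Pg f(0)+b$ on $\{v_3>0\}$, where $\iota\in\{0,1\}$ and $b\in E$. Then, uniformly in $\delta$,
\[
\|f\|_W\lesssim\sum_n\|f\|_{L^2(I_n)}+\|\nu^{-1}G\|_W+\|b\|_E
\]
whenever the right side is finite. Here $f$ is the representative given by Duhamel's formula.
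\end{lemma}
\begin{proof}
Choose $\alpha>0$ with $\nu\ge2\alpha|v_3|$, and let $\phi=e^{-\alpha|y-n|}$ and $u=\sqrt\mu\,|f|$. Duhamel's formula gives
\[
u(y,v)\le\mathbf 1_{v_3>0}\,e^{-\nu y/v_3}u(0,v)+\mathcal T\big(\mathsf ku+\sqrt\mu|G|\big),
\]
where $\mathsf ku=\int\mathsf k(v,v')u(y,v')\,dv'$ and
\[
\mathcal Tu(y,v)=\int_0^\infty|v_3|^{-1}e^{-\nu|y-y'|/|v_3|}u(y',v)\,dy' .
\]
For each $v$,
\[
\phi\,\mathcal Tu\lesssim\min\Big\{\nu^{-1}\sup_y\phi u,\ \ |v_3|^{-1/2}\|\phi u\|_{L^2_y}\Big\}.
\]
Let $\Theta_n=\|\phi f\|+\sup_y\phi\|\nu^{-1}G\|_E+\phi(0)\|b\|_E$. Since $\mathsf k(v,\cdot)$ is bounded in $L^2$, we get
\[
\phi u\lesssim(1+|v_3|^{-1/2})\,\Theta_n\qquad\text{for }v_3<0 .
\]
This bounds $\phi(0)|\Pg f(0)|$, and the same inequality follows for $v_3>0$.

By (b), $\int\mathsf k(v,v')(1+|v_3'|^{-1/2})\,dv'\lesssim1$. A second use of Duhamel's formula therefore gives $\phi u\lesssim\Theta_n$. Each further use gains a power of $1+|v|$, up to the fourth. Thus $\sup_{I_n}\|f\|_E\lesssim\Theta_n$, and we sum over $n$.
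\end{proof}

\begin{corollary}\label{C-ex}
Let $\delta\ne0$, $\nu^{-1}G\in W$ and $b$ be admissible. Then \eqref{mode} has a unique solution in $W$. If $|\delta|\ge c$, it satisfies $\|f\|_W\le C_c(\|\nu^{-1}G\|_W+\|b\|_E)$.
\end{corollary}
\begin{proof}
For existence we may subtract $be^{-y}$ and assume $b=0$. By (a) and \eqref{bdry}, the operator in \eqref{mode} is accretive in $L^2$. If $K$ is removed and a constant $\lambda>0$ is added, it is inverted explicitly: one integrates first for $v_3<0$ and then for $v_3>0$. Since $K$ is bounded, the operator is maximal accretive.

So \eqref{mode} can be solved with $G$ replaced by $G-\lambda f$, for every $\lambda>0$. Lemma \ref{L-L2} with $\phi=1$ and $c=|\delta|/\e$ bounds these solutions as $\lambda\to0$. This gives a solution in $L^2$, which is unique by the same lemma. Finally, apply Lemma \ref{L-L2} with $\alpha=\alpha_0$ and $y_0=n$, sum over $n$, and use Lemma \ref{L-Linf}.
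\end{proof}

\subsection{The kinetic part of the solution}
The next lemma reduces Proposition \ref{P-lin} at low frequencies to an estimate on the moments.

\begin{lemma}\label{L-Kn}
Let $|\delta|\le1/2$, and let $S,b$ be as in Proposition \ref{P-lin}. Let $f$ solve \eqref{mode} and be bounded in $E$. Assume that $f\in W$ if $\delta\ne0$, and that $p=0$ if $\delta=0$. Put $Z=\|S\|_V+\|b\|_E+|\delta|\|f\|_W$. Then
\begin{gather}
\|(m,p,q)\|_\infty+\|(m,p,q)'\|_1\lesssim|\delta|\|f\|_W,\label{K1}\\
|a(0)|+\|\cR f-\cR\cI S\|_W\lesssim Z,\label{K2}\\
\cN_\delta(f)\lesssim\cN_\delta(S)+Z+\sigma\|f\|_W+\|a'\|_1 .\label{K3}
\end{gather}
\end{lemma}
\begin{proof}
If $\delta\ne0$, the moments vanish at infinity, and \eqref{K1} follows from \eqref{laws} and $\bP G=0$. If $\delta=0$, then $m=m(0)=0$ and $q$ is constant. Moreover $\lambda_ja_j'+q_j=\la A_j\nu S^{\rm o}\ra$ is integrable and $a_j$ is bounded, so $q=0$.

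For \eqref{K2}, let $\tilde S$ be the interpolant of $S$, and put $f^\sharp=\cI\tilde S$ and $f^\flat=f-f^\sharp$. Then
\[
v_3(f^\flat)'+Lf^\flat=G^\flat:=\nu(S-\tilde S)-v_3(f^\sharp)'-i\delta(v_1+\e)f ,
\]
and $\|\nu^{-1}G^\flat\|_W\lesssim Z$ by \eqref{interp}. The boundary datum of $f^\flat$ is
\[
b^\flat=b+\mathbf 1_{v_3>0}\big(\Pg f^\sharp(0)-f^\sharp(0)\big).
\]
It is admissible because $\la v_3f^\sharp\ra=0$. Also $\|b^\flat\|_E+|q(f^\flat)(0)|\lesssim Z$ by \eqref{K1}.

Let $r=\cR f^\flat$ and $\mathcal B=|f^\flat(0)-\Pg f^\flat(0)|_\gamma$. By \eqref{bdry} and \eqref{flux},
\[
\la v_3|r(0)|^2\ra\le2|b^\flat|_\gamma^2-\mathcal B^2+C\mathcal B\,|q(f^\flat)(0)|\le-\tfrac12\mathcal B^2+CZ^2 .
\]
By \eqref{Req}, $v_3r'+Lr=\Pi G^\flat$. Multiply by $\phi_n^2\bar r$, where $\phi_n=e^{-\alpha|y-n|}$ and $\alpha$ is a small constant. Since $L$ is coercive on the range of $\cR$, we obtain
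\[
\|\phi_nr\|+\phi_n(0)\mathcal B\lesssim\|\phi_n\nu^{-1/2}\Pi G^\flat\|+\phi_n(0)Z .
\]
Summing over $n$ gives $\sum_n\|r\|_{L^2(I_n)}+\mathcal B\lesssim Z$. In particular $|a(0)|\lesssim\mathcal B+\|S(0)\|_E\lesssim Z$.

Since $r(0)=\cR(f^\flat(0)-\Pg f^\flat(0))$, the incoming values of $r$ are bounded in $E$ by $C(\|b^\flat\|_E+\mathcal B)$. Lemma \ref{L-Linf} with $\iota=0$ now gives $\|r\|_W\lesssim Z$. Together with \eqref{interp}, this proves \eqref{K2}.

The bound on $\|f\|_V$ in \eqref{K3} follows from \eqref{split}, \eqref{K1} and \eqref{K2}. The odd part is
\[
f^{\rm o}=mv_3+\sum_jq_jA_j/\lambda_j+\cR\cI S^{\rm o}+(\cR f-\cR\cI S)^{\rm o}.
\]
For $\delta\ne0$ we have $\e\sigma^{-1}\|(m,q)\|_V\lesssim\e\sigma^{-1}|\delta|\|f\|_W=\sigma\|f\|_W$, while for $\delta=0$ we have $m=q=0$. The other two terms contribute $C(\e\|S^{\rm o}\|_{[\sigma]}+Z)$.
\end{proof}

\subsection{Proof of Proposition \ref{P-lin}}
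Let $\Theta=\e^{-1}\cN_\delta(S)+\|b\|_E$. For $\delta\ne0$, existence and uniqueness come from Corollary \ref{C-ex}. For $|\delta|\le1/2$, Lemma \ref{L-Kn} shows that it is enough to prove
\begin{equation}\label{goal}
(\sigma+|\delta|)\|f\|_W+\|a'\|_1\lesssim\Theta .
\end{equation}
Let $s_0\in(0,1/2]$ be a small constant, fixed in the first case below.

\medskip\noindent\textbf{Case 1: $0<|\delta|\le s_0^2\e$.} Put $s=\sqrt{|\delta|/\e}\le s_0$, so that $\sigma=\e s$ and $|\delta|=\sigma s$. Let
\[
\Theta_1=\Theta+s\sigma\|f\|_W,\qquad r=\cR f .
\]
We have $Z\lesssim\Theta_1$ and $s\|S\|_W\le\Theta$. Hence \eqref{K2} gives
\begin{equation}\label{r}
|a(0)|+s\|r\|_W\lesssim\Theta_1 .
\end{equation}
Let $O(r)$ denote a linear functional of $r(y)$, uniformly bounded on $E$. Inserting \eqref{split} into \eqref{laws}, we obtain
\begin{equation}\label{ode}
\begin{aligned}
m'&=-i\delta\big(a_1+\e(p-a_0)+O(r)\big),&p'&=-i\delta(\e m+q_1),\\
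q_1'&=-i\delta\big(\e a_1+p+O(r)\big),&q_2'&=-i\delta\big(\e a_2+O(r)\big),\\
q_0'&=-i\delta\big(\tfrac52\e a_0-\e p+O(r)\big),&\lambda_ja_j'+q_j&=H_j,
\end{aligned}
\end{equation}
where $H_j=\la A_j\nu S^{\rm o}\ra-i\delta\la(v_1+\e)A_jf\ra$. By the definition of $\|\cdot\|_{[\sigma]}$ and \eqref{interp}, we can write $H=H^1+H^2$ with
\[
\|H^1\|_1+\sigma^{-1}\big(|H^2(0)|+\|(H^2)'\|_1\big)\lesssim\Theta_1 .
\]
We also have $s\|H\|_1\lesssim\Theta_1$.

\emph{The acoustic system.} The combination $\nn=\e m-q_1+\frac25\e q_0$ eliminates $a$ from \eqref{ode}:
\[
\nn'=i\delta\big(1-\tfrac35\e^2\big)p+\delta\,O(r),\qquad p'=-i\delta\big(\nn+2q_1-\tfrac25\e q_0\big).
\]
Here we use that the wall is subsonic. Let $\beta_0=(1-\frac35\e^2)^{1/2}\gtrsim1$. Apply Lemma \ref{L-ode} with $X=\nn$, $Y=i\beta_0\,{\rm sgn}(\delta)\,p$ and $\zeta=\beta_0|\delta|$. Since $m(0)=0$, the quantity $\mathcal P=s\|(\nn,p)\|_1$ satisfies
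\begin{equation}\label{P1}
\mathcal P\lesssim\sigma^{-1}|q(0)|+s\|r\|_W+s\|q\|_1 .
\end{equation}

\emph{The heat equations.} By \eqref{ode}, $q_j'=-i\e\delta c_j(a_j+R_j)$ with $|R_j|\lesssim\e^{-1}(|p|+|O(r)|)$. Lemma \ref{L-heat} and \eqref{r} give
\begin{equation}\label{P2}
\sigma\|a\|_1+\|a'\|_1\lesssim\Theta_1+\mathcal P,\qquad\sigma^{-1}|q(0)|\lesssim\Theta_1+\e^{-1}\|p\|_\infty .
\end{equation}
Since $q_j=H_j-\lambda_ja_j'$, it follows that
\begin{equation}\label{P3}
s\|q\|_1\lesssim\Theta_1+s\mathcal P .
\end{equation}

\emph{Closing the estimate.} The pressure varies slowly, and this provides a small factor:
\[
\e^{-1}\|p\|_\infty\le\e^{-1}\|p'\|_1\lesssim s^2\|(\nn,q)\|_1\lesssim s\mathcal P+\Theta_1 .
\]
Inserting this bound, \eqref{P2} and \eqref{P3} into \eqref{P1} gives $\mathcal P\lesssim\Theta_1+s\mathcal P$. So $\mathcal P\lesssim\Theta_1$ if $s_0$ is small. Moreover
\[
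\sigma\|m\|_1=s\|\e m\|_1\lesssim\mathcal P+s\|q\|_1\lesssim\Theta_1 .
\]
For a scalar function, $\|X\|_W\le\|X\|_1+\|X'\|_1$. Combining the above bounds with \eqref{split} and \eqref{K1}, we get
\[
\sigma\|f\|_W+\|a'\|_1\lesssim\Theta+s\sigma\|f\|_W .
\]
We now fix $s_0$ small enough to absorb the last term. This proves \eqref{goal}.

\medskip\noindent\textbf{Case 2: $s_0^2\e<|\delta|\le s_0^2$.} Now $d=|\delta|$ and $\e\lesssim\sigma\lesssim d$, so $\|S\|_W\lesssim\Theta$. Let $f^0$ solve \eqref{mode} with the same $S$ and $b$, but with $\e$ replaced by $\e'=d/s_0^2\in(\e,1]$. Case 1 applies to $f^0$ and gives
\[
\|f^0\|_V+d\|f^0\|_W+\|a(f^0)'\|_1\lesssim\|S\|_V/\e'+\|S\|_W+\|b\|_E\lesssim\Theta .
\]
The difference $f^1=f-f^0$ solves \eqref{mode} with $b=0$ and $G=i\delta(\e'-\e)f^0$. Thus $\|G(y)\|_E\lesssim d^2\|f^0(y)\|_E$.

Let $J_n=[n/d,(n+1)/d]$. On each $J_n$, the supremum of $f^0$ is bounded by its average plus its oscillation. Therefore
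\[
\sum_n\sup_{J_n}\|f^0\|_E\lesssim d\|f^0\|_W+\|f^0\|_V\lesssim\Theta,\qquad\sum_n\|G\|_{L^2(J_n)}\lesssim d^{3/2}\Theta .
\]
Apply Lemma \ref{L-L2} with $\alpha=\alpha_0$ and $y_0=n/d$, and sum over $n$:
\[
\sum_n\Big(\|(f^1)^\perp\|_{L^2(J_n)}+d\|f^1\|_{L^2(J_n)}\Big)\lesssim d^{1/2}\Theta .
\]
The Cauchy--Schwarz inequality on each $J_n$ gives
\[
\|q(f^1)\|_1+d\sum_n\|f^1\|_{L^2(I_n)}\lesssim\Theta .
\]
Lemma \ref{L-Linf} then yields $d\|f^1\|_W\lesssim\Theta$, and the last equation in \eqref{laws} yields $\|a(f^1)'\|_1\lesssim\Theta$. This proves \eqref{goal}.

\medskip\noindent\textbf{Case 3: $|\delta|>s_0^2$.} Here $\sigma\gtrsim\e$. By Corollary \ref{C-ex},
\[
\cN_\delta(f)\lesssim\|f\|_W\lesssim\|S\|_W+\|b\|_E\lesssim\Theta .
\]

\medskip\noindent\textbf{Case 4: $\delta=0$.} For a bounded solution with $p=0$, we saw in Lemma \ref{L-Kn} that $q=0$. So $\|a'\|_1\lesssim\|S^{\rm o}\|_W\le\Theta$, which is \eqref{goal}. This estimate also gives uniqueness.

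To construct a solution, take $\delta_n=n^{-2}$ and $S_n=S\mathbf 1_{[0,n]}$. Then $\cN_{\delta_n}(S_n)\lesssim\cN_0(S)$. By the previous cases, the corresponding solutions $f_n$ are uniformly bounded in $E$, and so are the functions $\nu^{-1}v_3f_n'$. A weak-$*$ limit is a bounded solution of \eqref{mode} with $\delta=0$, including the boundary condition. Its moment $p$ is constant, and we subtract this constant. \qed

\subsection{The approximate solution and its remainder}
Let $g$ be smooth and $h=\sqrt\kappa$ small, so that $\ell=\e h^2$. Constants in this subsection may depend on $g$. We use the notation $O_b,O_e$ of Section \ref{S-outer} for functions with values in $E$.

\begin{lemma}\label{L-size}
If $R=O_b(A)$, then $\|R\|_\cX\lesssim A/h$. If $R=O_e(A)$, then $\|R\|_\cX\lesssim A/h^2$. The latter bound improves to $A/h$ if the average of $R^{\rm o}$ in $x_1$ is $O_e(hA)$.
\end{lemma}
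\begin{proof}
In both cases $\|\hat R_k\|_V\lesssim A(1+|k|)^{-4}$. Since $x_3=\e h^2y$, the norm $\|\hat R_k\|_W$ obeys the same bound multiplied by $(\e h)^{-1}$ in the first case, and by $(\e h^2)^{-1}$ in the second. For $k\ne0$ we have $\e h\lesssim\sigma\le\e h|k|^{1/2}$. In the first case we estimate the odd part in $W$. In the second we estimate it in $V$ if $k\ne0$, and in $W$ if $k=0$.
\end{proof}

\begin{proposition}\label{P-app}
There is $F^a=\mu(1+f^a)$, with $f^a\in\cX$, which satisfies \eqref{norm} and
\[
\ell\,\xi\cdot\nabla_xF^a-Q(F^a,F^a)=\mu\nu S^a,\qquad\bP(\nu S^a)=0,\qquad\|S^a\|_\cX\lesssim\e^2h .
\]
Moreover $\sup_x\|(F^a-M^P)/\mu\|_E\lesssim\e h$. The function $F^a$ satisfies \eqref{BC} up to an error $\mu b^a$, whose Fourier coefficients are admissible and satisfy $\sum_k\|\hat b^a_k\|_E\lesssim\e h$.

For the data $tg$, $0\le t\le1$, these bounds are uniform. The function $f^a$ is continuous in $t$ with values in $\cX$, and it vanishes at $t=0$.
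\end{proposition}
\begin{proof}
Let $M^a=M[\rho^a,\e u^a,T^a]$, and let $M_\infty$ be the limit of $M^P$ as $z\to\infty$. Then
\begin{equation}\label{MM}
(M^a-M^P)/\mu=O_b(\e h)+O_e(\e h),\qquad(M^P-M_\infty)/\mu=O_b(\e).
\end{equation}

\emph{The Chapman--Enskog term.} Put $f^P=M^P/\mu-1$, which is small in $E$. By a Neumann series, $L-2\Gamma(f^P,\cdot)$ is an isomorphism from $E\cap(\ker L)^\perp$ onto $\nu E\cap(\ker L)^\perp$. It depends analytically on $\e w$. Since $\rho T=1$, we have $\bP(v_3\pt_zf^P)=0$. So there is a unique $F^1\in\mu E$, with no mass, momentum or energy, such that
\[
2Q(M^P,F^1)=\e h\,\xi_3\pt_zM^P .
\]
It is odd in $v_3$, and $F^1/\mu=O_b(\e^2h)$. We claim that
\begin{equation}\label{CE}
\int\xi_3\psi_jF^1\,d\xi=-\e^2hD_j,\qquad j=0,1,2 .
\end{equation}
Let $\mathbf c=(v-\e(w_1,w_2,0))/\sqrt T$. When $T<1$, the function
\[
-\e^2h\,\rho^{-1}M^P\Big(T^{-1}A_0(\mathbf c)\,\pt_zw_0+T^{-1/2}\sum_{j=1,2}A_j(\mathbf c)\,\pt_zw_j\Big)
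\]
belongs to $\mu E$. By scaling and Galilean invariance it equals $F^1$, and \eqref{CE} follows from \eqref{lambda}. Both sides of \eqref{CE} are linear in $\pt_zw$, with coefficients analytic in $\e w$. Hence the identity holds without the restriction $T<1$.

\emph{Correcting the conservation laws.} Set $\psi_3=v_3$. By \eqref{CE}, ${\rm div}\,\bJ=0$ and the Gaussian moments of $M^a$,
\[
\int\xi\cdot\nabla_x(M^a+F^1)\,d\xi=0,\qquad\int\psi_j\,\xi\cdot\nabla_x(M^a+F^1)\,d\xi=\e^2\Delta_j,\quad0\le j\le3 .
\]
For $j\le2$, let $E_j=v_3\psi_j/\la v_3^2\psi_j^2\ra$ and $\Xi_j=\int_{x_3}^\infty\Delta_j$. Let $E_3=(v_3^2-v_2^2)/2$ and $\Xi_3=\int_{x_3}^\infty(\Delta_3+\pt_1\Xi_1)$. Define
\[
F^a=M^a+F^1+\e^2\mu\sum_{j=0}^3\Xi_jE_j .
\]
Each $E_j$ is orthogonal to $\ker L$, and $\la v_3\psi_lE_j\ra=\delta_{jl}$ for $0\le j,l\le3$. The only nonzero flux in the direction $x_1$ is $\la v_1\psi_3E_1\ra=1$. Hence $F^a$ satisfies the five conservation laws exactly, that is, $\bP(\nu S^a)=0$. In particular the left side of \eqref{norm} is constant, and it equals its limit $\rho_\infty T_\infty=1$.

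By Lemma \ref{L-Delta}, $\Xi_j=O_b(h^2)+\Xi_j^e$ with $\Xi_j^e=O_e(h^2)$. For $j\le2$, the average of $\Xi_j^e$ in $x_1$ is $O_e(h^3)$.

\emph{The remainder.} The term $\ell\xi_3\pt_3M^P$ cancels $2Q(M^P,F^1)$, and $Q(M^a,M^a)=0$. We estimate the other terms by \eqref{MM} and (c). All of them are $O_b(\e^2h^2)+O_e(\e^2h^3)$, except for the collision of $M_\infty$ with the outer part of the corrector. Thus
\[
S^a=O_b(\e^2h^2)+O_e(\e^2h^3)-2\e^2\sum_{j=0}^3\Xi_j^e\,B(M_\infty/\mu,E_j).
\]
The term with $j=3$ is even in $v_3$, and the other three have average $O_e(\e^2h^3)$. Lemma \ref{L-size} gives $\|S^a\|_\cX\lesssim\e^2h$.

At the wall, $M^P$ satisfies \eqref{BC} exactly, and $(F^a-M^P)/\mu$ is $O(\e h)$ together with its $x_1$-derivatives. This bounds $b^a$. It is admissible because $\int\xi_3F^a\,d\xi=\e\bJ_3=0$ there. Finally, $f^a$ is the sum of the even constant $M_\infty/\mu-1$ and of terms of type $O_b$ and $O_e$. So it belongs to $\cX$. The statements about $t$ follow from Proposition \ref{P-Pr}.
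\end{proof}

\section{Proof of the main theorems}
\begin{proof}[Proof of Theorem \ref{T1}]
In terms of $f$, the boundary condition \eqref{BC} reads
\[
f=\Pg f+\varpi\,(1+\Pg f),\qquad\varpi=\mathbf 1_{v_3>0}\Big(T_w^{-2}\,e^{\frac{|v|^2}2-\frac{|\xi-u_w|^2}{2T_w}}-1\Big).
\]
The function $\varpi$ is admissible, depends holomorphically on $\e g$, and vanishes for $g=0$. Expanding it in a power series gives $\sum_k\|\hat\varpi_k\|_E\lesssim\e\|g\|_A$, with a similar bound for differences.

Given $f\in\cX$, let $\mathcal Sf$ be the solution of the linear problem with source $\nu B(f,f)$ and boundary datum $\varpi(1+\Pg f)$. We solve it mode by mode with Proposition \ref{P-lin}. By \eqref{alg},
\begin{align*}
\|\mathcal Sf\|_\cX&\lesssim\e^{-1}\|f\|_\cX^2+\e\|g\|_A(1+\|f\|_\cX),\\
\|\mathcal Sf-\mathcal Sf'\|_\cX&\lesssim\big(\e^{-1}\|f\|_\cX+\e^{-1}\|f'\|_\cX+\e\|g\|_A\big)\|f-f'\|_\cX .
\end{align*}
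For small $\eta$, the map $\mathcal S$ preserves real functions and is a contraction on a ball of radius $C\e\eta$. Its fixed point solves \eqref{BE}, \eqref{BC} and \eqref{norm}. It satisfies
\begin{equation}\label{Lip}
\|f\|_\cX\lesssim\e\|g\|_A,\qquad\|f[g]-f[g']\|_\cX\lesssim\e\|g-g'\|_A .
\end{equation}
Any solution in the ball is a fixed point, which gives uniqueness.

\emph{Positivity.} By \eqref{Lip}, $F>0$ for $|v|\le R$, where $R\to\infty$ as $\eta\to0$. The incoming values of $F$ at the wall are positive, and its collision frequency is at least $\nu/2$. Let $F^-=\max\{-F,0\}=\mu f^-$. The gain term satisfies $Q^+(F,F)\ge-2Q^+(|F|,F^-)$. We integrate along the backward ray, which either meets the wall or goes to infinity. With $\Gamma^+$ the gain part of $\Gamma$, this gives
\[
f^-(x,v)\le4\,\mathbf 1_{|v|>R}\ \nu^{-1}\sup_{x'}\big(\Gamma^+(1,f^-)+\Gamma^+(|f|,f^-)\big)(x',v).
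\]
By (b) and (c),
\[
\sup_x\|f^-\|_E\le C(R^{-2}+\eta)\sup_x\|f^-\|_E .
\]
Hence $f^-=0$ for small $\eta$.

\emph{The limit at infinity.} The nonzero modes of $f$ lie in $W$, and the zero mode lies in $V$. So $f$ converges in $E$, uniformly in $x_1$, to some $f_\infty(v)$. Then $v_3\hat f_0'$ converges to $-Lf_\infty+\Gamma(f_\infty,f_\infty)$. This limit must vanish, since $\hat f_0$ is bounded. By the $H$-theorem, $\mu(1+f_\infty)$ is a Maxwellian. The zero mode has $m=p=0$, so this Maxwellian has no normal velocity and has pressure one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose first that $g$ is smooth and $h=\sqrt\kappa$ is small. For the data $tg$, let $f^R=f-f^a\in\cX$. It solves the linear problem with source and boundary datum
\[
\nu\big(2B(f,f^R)-B(f^R,f^R)-S^a\big),\qquad\varpi\Pg f^R-b^a ,
\]
and its zero mode has $p=0$. Propositions \ref{P-lin} and \ref{P-app}, with \eqref{alg} and \eqref{Lip}, give
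\[
\|f^R\|_\cX\le C\eta\|f^R\|_\cX+C\e^{-1}\|f^R\|_\cX^2+C_g\e h .
\]
Here $C$ does not depend on $g$, so we may assume $C\eta\le1/4$. The function $t\mapsto\|f^R\|_\cX$ is continuous and vanishes at $t=0$. If $h\le h_0(g)$, a continuity argument gives
\begin{equation}\label{rem}
\|f-f^a\|_\cX\le2C_g\,\e h\qquad\text{for }0\le t\le1 .
\end{equation}
Together with Proposition \ref{P-app}, this proves $\mathcal E(\kappa)\le C_g\sqrt\kappa$. For $h>h_0(g)$ the same bound holds with a larger constant, because $\mathcal E(\kappa)\lesssim\eta$.

For general $g$, let $g^N$ be its $N$-th Fourier partial sum. By \eqref{Lip} and the Lipschitz dependence in Proposition \ref{P-Pr},
\[
\mathcal E(\kappa)\le C\|g-g^N\|_A+C_{g^N}\sqrt\kappa .
\]
Let $\kappa\to0$ and then $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
Letting $x_3\to\infty$ in Theorem \ref{T2} gives
\[
|u_{F,1}-\e U_\infty|+|T_F-T_\infty|\lesssim\e\,\mathcal E(\kappa).
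\]
The result follows from Lemma \ref{L-BW} and the continuity of $w$ in $\e$.
\end{proof}

\begin{remark}
For smooth $g$, the rate $\sqrt\kappa$ is optimal whenever $\mm_\infty\not\equiv0$. Indeed, by \eqref{rem}, each nonzero mode of $f-f^a$ is $O(\e\kappa)$ in $L^1(dx_3)$. On $1\le x_3\le2$, the normal momentum of $F^a$ is $\e\sqrt\kappa\,\rho_\infty\pt_3\chi$ up to an exponentially small term, while that of $M^P$ is zero.
\end{remark}

\section{Appendix}
\subsection{Elementary lemmas}
\begin{lemma}\label{L-ode}
Let ${\rm Re}\,\zeta\ge|\zeta|/2>0$ and $0\le\alpha\le|\zeta|/4$. Given $X(0)$ and $F_1,F_2$ with finite norm $\|\cdot\|_{1,\alpha}$, the system
\[
X'=\zeta Y+F_1,\qquad Y'=\zeta X+F_2
\]
has exactly one bounded solution on $\R_+$. It satisfies
\[
|\zeta|\,\|(X,Y)\|_{1,\alpha}\lesssim|X(0)|+\|(F_1,F_2)\|_{1,\alpha},\qquad X(0)+Y(0)=-\int_0^\infty e^{-\zeta y}(F_1+F_2)\,dy .
\]
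\end{lemma}
\begin{proof}
Boundedness forces $(X+Y)(y)=-\int_y^\infty e^{\zeta(y-y')}(F_1+F_2)\,dy'$. The function $X-Y$ solves $(X-Y)'=-\zeta(X-Y)+F_1-F_2$, with initial value $2X(0)-(X+Y)(0)$. Both estimates follow from Fubini's theorem.
\end{proof}

\begin{lemma}\label{L-heat}
Let $\lambda\sim1$, and let $\tau\in\R$ with $|\tau|\sim\sigma^2>0$. Consider
\[
\lambda a'+q=H^1+H^2,\qquad q'=-i\tau(a+R).
\]
Let $0\le\alpha\le c\sigma$ with $c$ a small constant, and suppose that
\[
\Lambda=|a(0)|+\|H^1\|_{1,\alpha}+\sigma^{-1}\big(|H^2(0)|+\|(H^2)'\|_{1,\alpha}\big)
\]
and $\|R\|_{1,\alpha}$ are finite. For the given value $a(0)$ there is exactly one bounded solution, and
\[
\sigma\|a\|_{1,\alpha}+\|a'\|_{1,\alpha}\lesssim\Lambda+\sigma\|R\|_{1,\alpha},\qquad\sigma^{-1}|q(0)|\lesssim\Lambda+\sigma\int_0^\infty e^{-c\sigma y}|R|\,dy .
\]
\end{lemma}
\begin{proof}
Let $\zeta^2=i\tau/\lambda$ with ${\rm Re}\,\zeta>0$. Apply Lemma \ref{L-ode} with
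\[
X=a,\qquad Y=\frac{H^2-q}{\lambda\zeta},\qquad F_1=\frac{H^1}\lambda,\qquad F_2=\zeta R+\frac{(H^2)'}{\lambda\zeta}.\qedhere
\]
\end{proof}

\subsection{Bilinear estimates}
\begin{lemma}\label{L-alg}
For all $\delta_1,\delta_2\in\R$ and $0<\e\le\e_*$,
\[
\cN_{\delta_1+\delta_2}\big(B(f_1,f_2)\big)\lesssim\cN_{\delta_1}(f_1)\,\cN_{\delta_2}(f_2).
\]
\end{lemma}
\begin{proof}
Let $\sigma_1,\sigma_2,\sigma$ correspond to $\delta_1,\delta_2,\delta_1+\delta_2$. The function $\delta\mapsto\min\{1,\sqrt{\e|\delta|}\}$ is even and subadditive. So each of these three numbers is at most the sum of the other two. By (c),
\[
\|B(f_1,f_2)\|_V\lesssim\|f_1\|_V\|f_2\|_V,\qquad\|B(f_1,f_2)\|_W\lesssim\min\big\{\|f_1\|_W\|f_2\|_V,\ \|f_1\|_V\|f_2\|_W\big\}.
\]
With $\sigma\le\sigma_1+\sigma_2$, this controls the first two terms of the norm.

Since $B$ commutes with the reflection of $v_3$, the odd part of $B(f_1,f_2)$ is $B(f_1^{\rm e},f_2^{\rm o})+B(f_1^{\rm o},f_2^{\rm e})$. By symmetry it is enough to treat the first term. Write $f_2^{\rm o}=f^1+f^2$, with $f^2=0$ if $\sigma_2=0$. Then
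\[
\|B(f_1^{\rm e},f^1)\|_W\lesssim\|f_1\|_V\|f^1\|_W .
\]
Suppose that $\sigma_2>0$. If $\sigma_2\le2\sigma$, then
\[
\sigma^{-1}\|B(f_1^{\rm e},f^2)\|_V\lesssim\|f_1\|_V\;\sigma_2^{-1}\|f^2\|_V .
\]
Otherwise $\sigma_2\le2\sigma_1$, and
\[
\|B(f_1^{\rm e},f^2)\|_W\lesssim\sigma_1\|f_1\|_W\;\sigma_2^{-1}\|f^2\|_V .
\]
Taking the infimum over all decompositions gives
\[
\|B(f_1^{\rm e},f_2^{\rm o})\|_{[\sigma]}\lesssim\cN_{\delta_1}(f_1)\,\|f_2^{\rm o}\|_{[\sigma_2]},
\]
and we multiply by $\e$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BCN} C. Bardos, R. E. Caflisch, B. Nicolaenko, The Milne and Kramers problems for the Boltzmann equation of a hard sphere gas, Comm. Pure Appl. Math. 39 (1986).
\bibitem{Bat} G. K. Batchelor, On steady laminar flow with closed streamlines at large Reynolds number, J. Fluid Mech. 1 (1956).
\bibitem{CZ} Z. Chang, M. Zhong, Non-isothermal plane Couette flow for the Boltzmann equation in three dimensions, arXiv:2611.08159.
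\bibitem{CCD} H. Chen, J.-L. Chen, R. Duan, Half-space problem on the Boltzmann equation with zero Mach number at infinity, arXiv:2605.12914.
\bibitem{CGS} F. Coron, F. Golse, C. Sulem, A classification of well-posed kinetic layer problems, Comm. Pure Appl. Math. 41 (1988).
\bibitem{DLSS} R. Duan, S. Liu, S. Sakamoto, R. M. Strain, Global mild solutions of the Landau and non-cutoff Boltzmann equations, Comm. Pure Appl. Math. 74 (2021).
\bibitem{DLY} R. Duan, S. Liu, T. Yang, The Boltzmann equation for plane Couette flow, arXiv:2107.02458.
\bibitem{EGKM1} R. Esposito, Y. Guo, C. Kim, R. Marra, Non-isothermal boundary in the Boltzmann theory and Fourier law, Comm. Math. Phys. 323 (2013).
\bibitem{EGKM2} R. Esposito, Y. Guo, C. Kim, R. Marra, Stationary solutions to the Boltzmann equation in the hydrodynamic limit, Ann. PDE 4 (2018).
\bibitem{EGMW} R. Esposito, Y. Guo, R. Marra, L. Wu, Ghost effect from Boltzmann theory, arXiv:2301.09427.
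\bibitem{ELM} R. Esposito, J. L. Lebowitz, R. Marra, Hydrodynamic limit of the stationary Boltzmann equation in a slab, Comm. Math. Phys. 160 (1994).
\bibitem{FGLT} M. Fei, C. Gao, Z. Lin, T. Tao, Prandtl--Batchelor flows on a disk, arXiv:2111.03996.
\bibitem{FPZ} M. Fei, X. Pan, J. Zhao, Vanishing viscosity limit of the Navier--Stokes equations in a horizontally periodic strip, arXiv:2312.14376.
\bibitem{GVD} D. G\'erard-Varet, E. Dormy, On the ill-posedness of the Prandtl equation, J. Amer. Math. Soc. 23 (2010).
\bibitem{Gla} R. T. Glassey, The Cauchy Problem in Kinetic Theory, SIAM, 1996.
\bibitem{Gre} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).
\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, Arch. Ration. Mech. Anal. 197 (2010).
\bibitem{GHW} Y. Guo, F. Huang, Y. Wang, Hilbert expansion of the Boltzmann equation with specular boundary condition in half-space, Arch. Ration. Mech. Anal. 241 (2021).
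\bibitem{GI} Y. Guo, S. Iyer, Validity of steady Prandtl layer expansions, Comm. Pure Appl. Math. 76 (2023).
\bibitem{GN} Y. Guo, Toan T. Nguyen, Prandtl boundary layer expansions of steady Navier--Stokes flows over a moving plate, Ann. PDE 3 (2017).
\bibitem{GW} Y. Guo, Y. Wang, Validity of Prandtl expansion for steady compressible Navier--Stokes--Fourier flows, arXiv:2501.13360.
\bibitem{JK} J. Jang, C. Kim, Incompressible Euler limit from Boltzmann equation with diffuse boundary condition for analytic data, Ann. PDE 7 (2021).
\bibitem{JT} Z. Jia, T. Tao, Prandtl Batchelor flow in a periodic channel with counter moving walls, arXiv:2611.34443.
\bibitem{JLT} N. Jiang, Y.-L. Luo, S. Tang, Compressible Euler limit from Boltzmann equation with Maxwell reflection boundary condition in half-space, arXiv:2101.11199.
\bibitem{JWWZ} N. Jiang, C. Wang, Y. Wu, Z. Zhang, Incompressible Euler limit from the Boltzmann equation with Maxwell reflection boundary condition in the half-space, arXiv:2506.18420.
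\bibitem{KN} C. Kim, Trinh T. Nguyen, Validity of Prandtl's boundary layer from the Boltzmann theory, arXiv preprint, October 2024.
\bibitem{SC} M. Sammartino, R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space I, II, Comm. Math. Phys. 192 (1998).
\bibitem{SBGS} Y. Sone, C. Bardos, F. Golse, H. Sugimoto, Asymptotic theory of the Boltzmann system, for a steady flow of a slightly rarefied gas with a finite Mach number: general theory, Eur. J. Mech. B Fluids 19 (2000).
\bibitem{Wood} W. W. Wood, Boundary layers whose streamlines are closed, J. Fluid Mech. 2 (1957).
\end{thebibliography}
\end{document}
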